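\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\mathrm{id}}

\title{Continuous translations and asymptotically abelian flows on the spin-$\frac12$ chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The shift of the spin-$\frac12$ chain is conjugate to its own restriction to the even subalgebra. Hence it is the time-one map of a flow. The chain also has a translation invariant Hamiltonian dynamics, of long range, which is asymptotically abelian in norm on all observables.
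\end{abstract}

\section{Introduction}

Let $A=\bigotimes_{\Z}M_2$ be the $C^*$-algebra of the spin-$\frac12$ chain and let $\sigma$ be the shift on $A$. By a flow we mean a strongly continuous one-parameter automorphism group. Moriya and Narnhofer \cite{MN} posed the problem of constructing, or ruling out, a flow $\alpha$ on $A$ with $\alpha_1=\sigma$. In this paper we construct one.

For lattice fermions such a flow is obtained by second quantization of a logarithm of the bilateral shift (see \cite{GNVW,ZFFM,RWW}). The Jordan--Wigner transformation carries it to the even subalgebra $B$ of $A$, but it is proved in \cite{MN} that the resulting flow has no extension to $A$ interpolating the shift. The index theory of \cite{GNVW}, as extended by Ranard, Walter and Witteveen \cite{RWW}, shows moreover that $\sigma$ cannot be joined to the identity through automorphisms satisfying a uniform Lieb--Robinson bound.

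A related and older problem concerns time evolutions which are asymptotically abelian in norm, i.e., which satisfy $\|[\alpha_t(a),b]\|\to0$ as $|t|\to\infty$ for all $a$ and $b$. This condition and its $L^1$ version are standard hypotheses in the theory of stability, return to equilibrium and non-equilibrium states \cite[Section 5.4]{BR}, \cite{Ru}. The XY dynamics satisfies the condition on $B$ but not on $A$ \cite{A}. To our knowledge no translation invariant example on the whole algebra of a spin lattice was known, and Narnhofer \cite{N} has argued that there is none (see Remark \ref{rem:N}).

We treat both problems by showing that there is an isomorphism $\varphi$ of $A$ onto $B$ with
\[
 \varphi\circ\sigma=\sigma\circ\varphi .
\]
Every translation invariant quasi-free flow can then be moved to $A$ by $\varphi$, and no extension is needed. It was known that $B\cong A$ \cite{S}, and it follows from \cite{K} that $\sigma$ and $\sigma|B$ are outer conjugate. Outer conjugacy is not enough here, because asymptotic abelianness is not preserved by inner perturbations.

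In Section 2 we find automorphisms of $A$ which commute with $\sigma$, almost fix any given even elements, and shrink the odd part of any given element by a fixed factor. They are generated by the multispin Hamiltonians of Fendley \cite{F} and Alcaraz and Pimenta \cite{AP}, normalized so that the range can tend to infinity. We use only the commutation relations of these models, not their exact solution.

In Section 3 we obtain $\varphi$ as an infinite product of these automorphisms. This is a one-sided approximate intertwining in the sense of Elliott (\cite{E}, cf.\ \cite[2.3.5]{Ro}). In the intertwining argument for automorphisms in \cite{EK} the factors are inner and the result is an outer conjugacy. Our factors commute with $\sigma$, so we get a conjugacy.

In Section 4 we construct the flow interpolating $\sigma$. We also find a self-adjoint $h\in A$, within $O(R^{-1/2})$ of the observables in $[-R,R]$, with the following properties: the series $i\sum_j[\sigma^j(h),a]$ converges for every local $a$, the closure of this derivation generates a flow, and this flow is $L^1$-asymptotically abelian on a dense $*$-subalgebra of $A$. The results on flows extend to the lattice $\Z^\nu$ with any finite number of spins $\frac12$ at each site. Our Hamiltonian has infinite range, and we do not decide whether there is an example of finite range.

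\section{Odd parts}

Let $X_j,Y_j,Z_j$ be the Pauli matrices at $j\in\Z$, so that $\sigma(X_j)=X_{j+1}$ etc. For real $R\geq0$ let $A_R$ be the algebra of elements supported in $[-R,R]$, and let $E_R$ be the trace preserving conditional expectation onto $A_R$. Put $A_{\loc}=\bigcup_RA_R$.

Let $\Theta$ be the automorphism of $A$ with $\Theta(X_j)=-X_j$ and $\Theta(Z_j)=Z_j$. We call $a_\pm=(a\pm\Theta(a))/2$ the even and odd parts of $a$, and denote by $B$ the algebra of even elements. The algebra $B_{\loc}=B\cap A_{\loc}$ is spanned by the even Pauli monomials and is generated by the $Z_j$ and the $X_jX_{j+1}$.

For a positive integer $L$ we set
\[
 Q_r=X_rZ_{r+1}Z_{r+2}\cdots Z_{r+L},\qquad r\in\Z,
\]
suppressing $L$ from the notation. These are odd self-adjoint unitaries. Any two Pauli monomials commute or anticommute, and $Q_r$ anticommutes with
\begin{equation}\label{eq:rel}
\begin{array}{lcl}
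 Q_s & \text{if and only if} & 0<|r-s|\leq L,\\
 Z_j & \text{if and only if} & r=j,\\
 X_j & \text{if and only if} & j-L\leq r<j,\\
 X_jX_{j+1} & \text{if and only if} & r\in\{j-L,\,j\},\\
 Y_jY_{j+1} & \text{if and only if} & r\in\{j-L,\,j+1\}.
\end{array}
\end{equation}
The derivation
\[
 D_L(x)=iL^{-1/2}\sum_{r\in\Z}[Q_r,x],\qquad x\in A_{\loc},
\]
comes from a translation invariant interaction of finite range. Hence its closure generates a flow $\gamma^L$ on $A$ which commutes with $\sigma$ \cite[6.2.4]{BR}. We put
\[
 \beta_L=\gamma^L_{1/6}.
\]

The intervals $J_m=\{mL,\ldots,mL+L-1\}$, $m\in\Z$, will be called blocks. Let
\[
 G_m=L^{-1/2}\sum_{r\in J_m}Q_r .
\]
The summands anticommute with each other, so $G_m$ is an odd self-adjoint unitary. It is supported in $J_m\cup J_{m+1}$ and commutes with $G_n$ unless $|m-n|=1$. We have $D_L(x)=i\sum_m[G_m,x]$.

\begin{lem}\label{lem:odd}
$\|\beta_L(X_0)_-\|\leq\sqrt{35}/6$ for every $L$.
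\end{lem}

\begin{proof}
By \eqref{eq:rel}, $X_0$ anticommutes with $G_{-1}$ and commutes with the other $G_m$. Hence $V=iG_{-1}X_0$ is an even self-adjoint unitary, and
\[
 D_L(X_0)=2V,\qquad D_L(V)=iD_L(G_{-1})X_0-2X_0 .
\]
Since $D_L(G_{-1})=i[G_{-2}+G_0,G_{-1}]$ has norm at most $4$, we get $\|D_L^2(X_0)\|\leq12$. By Taylor's formula,
\[
 \|\gamma^L_t(X_0)-X_0-2tV\|\leq6t^2 .
\]
Let $U=\beta_L(X_0)$. Taking $t=1/6$ and passing to even parts gives $\|U_+-V/3\|\leq1/6$. As $U_+$ is self-adjoint and $V$ is unitary, $U_+^2\geq1/36$. The even part of the identity $U^2=1$ is $U_+^2+U_-^2=1$. Hence $U_-^2\leq35/36$.
\end{proof}

To control the generator of the time evolution in Section 4 we shall work with a norm stronger than the operator norm. It is built from the XY Hamiltonian.

\begin{df}
Let $e=\frac12(X_0X_1+Y_0Y_1)$ and let $H_I=\sum_{j\in I}\sigma^j(e)$ for a finite set $I\subset\Z$. For $a\in A$ put
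\[
 p(a)=\sup_I\|[H_I,a]\|\in[0,\infty].
\]
Let $\D$ be the set of $a\in A$ such that $\|a-E_n(a)\|$ tends to zero exponentially fast as $n\to\infty$.
\end{df}

The seminorm $p$ is lower semicontinuous, finite on $A_{\loc}$, and invariant under $\sigma$ and $\Theta$. It satisfies $p(ab)\leq p(a)\|b\|+\|a\|p(b)$. The set $\D$ is a $*$-subalgebra which contains $A_{\loc}$ and is invariant under $\sigma$ and $\Theta$.

The third part of the next lemma is a bound of Lieb--Robinson type \cite{LR}. We prove it because the dependence on $L$ matters.

\begin{lem}\label{lem:est}
There is a constant $C$ such that the following hold for all $L$ and all $|t|\leq1/6$.
\begin{enumerate}
\item[(i)] $p(Q_r)\leq4$ and $p(G_m)\leq4$.
\item[(ii)] If $x$ is supported in three consecutive blocks, then
\[
 p(\gamma^L_t(x))\leq C(p(x)+\|x\|).
\]
\item[(iii)] If $x\in A_r$ and $s>0$, then
\[
 \|(\id-E_{r+s})(\gamma^L_t(x))\|\leq36\,(2/3)^{\lfloor s/L\rfloor}\|x\|\leq48\,(L/s)\,\|x\| .
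\]
In particular $\gamma^L_t(\D)=\D$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By \eqref{eq:rel}, exactly four of the operators $X_jX_{j+1}$, $Y_jY_{j+1}$ fail to commute with $Q_r$. This gives $p(Q_r)\leq4$. It also shows that $[H_I,G_m]$ is the sum of four expressions
\[
 L^{-1/2}\sum_{r\in J_m,\ r+d\in I}W_{r+d}\,Q_r ,
\]
where either $W_j=X_jX_{j+1}$ and $d\in\{0,L\}$, or $W_j=Y_jY_{j+1}$ and $d\in\{-1,L\}$.

In each expression the $W_j$ commute with each other. Moreover $W_{r+d}$ anticommutes with $Q_r$ and commutes with the other $Q_s$, $s\in J_m$, because the two exceptional indices in \eqref{eq:rel} differ by at least $L$. So the summands are mutually anticommuting skew-adjoint unitaries. There are at most $L$ of them, and hence each expression has norm at most $1$.

(ii) Suppose that $x$ is supported in $k$ consecutive blocks. Then at most $k+1$ of the $G_m$ fail to commute with $x$, and $D_L$ enlarges the support by at most one block on each side. By (i),
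\[
 \|D_L(x)\|\leq2(k+1)\|x\|,\qquad p(D_L(x))\leq2(k+1)(p(x)+4\|x\|).
\]
With $c_{k,n}=2^n(k+1)(k+3)\cdots(k+2n-1)$, induction gives
\[
 \|D_L^n(x)\|\leq c_{k,n}\|x\|,\qquad p(D_L^n(x))\leq c_{k,n}(p(x)+4n\|x\|).
\]
The series $\sum_nc_{k,n}t^n/n!$ has radius of convergence $1/4$. Thus for $|t|\leq 1/6$ we have $\gamma^L_t(x)=\sum_nt^nD_L^n(x)/n!$, and (ii) follows by taking $k=3$.

(iii) Let $R=r+s$. Let $J_m$ be a block not contained in $[-R,R]$, let $j$ be its point farthest from $0$, and put $N_m=\lfloor(|j|-r)/L\rfloor$. If $u$ is a unitary supported in $J_m$ and $n<N_m$, then $D_L^n(u)$ is supported outside $[-r,r]$. Since $c_{1,n}=4^nn!$, we obtain
\[
 \|[\gamma^L_t(x),u]\|=\|[x,\gamma^L_{-t}(u)]\|\leq2\|x\|\sum_{n\geq N_m}(2/3)^n=6\,(2/3)^{N_m}\|x\|.
\]
The expectation $E_R$ is the product, over these blocks, of the averages over the unitaries supported in $J_m\setminus[-R,R]$. Each average is contractive. Hence the norm in question is at most $6\|x\|\sum_m(2/3)^{N_m}$.

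On each side of $0$ the $N_m$ are distinct integers not less than $\lfloor s/L\rfloor$. This proves the first inequality, and the second follows from $(n+1)(2/3)^n\leq4/3$. Applying the first inequality to $x=E_n(a)$ with $r=s=n$ shows that $\gamma^L_{\pm t}(a)\in\D$ for $a\in\D$.
\end{proof}

\begin{lem}\label{lem:tail}
Let $\pi$ be a unital $*$-endomorphism of $A$ commuting with $\sigma$, and suppose that $p(\pi(X_0))$ and $p(\pi(Z_0))$ are at most $K<\infty$. Then for $a\in\D$,
\[
 p(\pi(a-E_n(a)))\leq K\varepsilon_n(a),
\]
where $\varepsilon_n(a)$ does not depend on $\pi$ and tends to zero as $n\to\infty$.
\end{lem}

\begin{proof}
The $X_j$ and $Z_j$ with $|j|\leq n$ generate a finite group which spans $A_n$. Each element $u$ of this group is, up to sign, a product of at most $2(2n+1)$ generators. So $p(\pi(u))\leq2K(2n+1)$.

Let $y$ be the average of $\pi(u)^*H_I\pi(u)$ over the group. Then $y$ commutes with $\pi(A_n)$ and $\|H_I-y\|\leq2K(2n+1)$. Hence
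\[
 p(\pi(x))\leq4K(2n+1)\|x\|,\qquad x\in A_n .
\]
We may therefore take $\varepsilon_n(a)=4\sum_{m\geq n}(2m+3)\|E_{m+1}(a)-E_m(a)\|$.
\end{proof}

By Lemma \ref{lem:est}(ii) there is an $M<\infty$ which bounds $p(X_0)$, $p(Z_0)$, $p(\beta_L(X_0))$ and $p(\beta_L(Z_0))$ for all $L$. We fix $\lambda\in(0,1)$ so small that
\[
 \kappa=\sqrt{35}/6+2\lambda M<1,
\]
and define
\[
 \|a\|_1=\|a\|+\lambda p(a).
\]
With this norm $\{a\in A:\ p(a)<\infty\}$ is a Banach algebra, on which $\sigma$ and $\Theta$ act isometrically. Let $A^1$ be the closure of $A_{\loc}$ in this Banach algebra. Then $B^1=B\cap A^1$ is the closure of $B_{\loc}$. Lemma \ref{lem:tail} with $\pi=\id$ shows that $\D\subset A^1$.

\begin{lem}\label{lem:even}
If $b\in\D\cap B$, then $\|\beta_L(b)-b\|_1\to0$ as $L\to\infty$.
\end{lem}

\begin{proof}
By \eqref{eq:rel},
\[
 D_L(Z_0)=2iL^{-1/2}Q_0Z_0,\qquad D_L(X_0X_1)=2iL^{-1/2}(Q_{-L}+Q_0)X_0X_1 .
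\]
These elements are supported in $J_{-1}\cup J_0\cup J_1$, and by Lemma \ref{lem:est}(i) their $\|\cdot\|_1$-norms are $O(L^{-1/2})$. Since
\[
 \beta_L(b)-b=\int_0^{1/6}\gamma^L_t(D_L(b))\,dt,\qquad b\in A_{\loc},
\]
Lemma \ref{lem:est}(ii) gives the assertion for $b=Z_0$ and $b=X_0X_1$. By taking translates, products and sums we get it for all $b\in B_{\loc}$.

If $b\in\D\cap B$, then $E_n(b)\in B_{\loc}$. By Lemma \ref{lem:tail}, both $\|b-E_n(b)\|_1$ and $\sup_L\|\beta_L(b-E_n(b))\|_1$ tend to zero as $n\to\infty$. The general case follows.
\end{proof}

\begin{prop}\label{prop:key}
For every $a\in\D$,
\[
 \limsup_{L\to\infty}\|\beta_L(a)_-\|_1\leq\kappa\|a_-\|_1,\qquad
 \limsup_{L\to\infty}\|\beta_L(a)-a\|_1\leq3\|a_-\|_1 .
\]
\end{prop}

\begin{proof}
Write $a=a_++(a_-X_0)X_0$, and note that $a_+$ and $a_-X_0$ belong to $\D\cap B$. The unitaries $U_L=\beta_L(X_0)$ are bounded in $\|\cdot\|_1$. So Lemma \ref{lem:even} gives
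\[
 \beta_L(a)=a_++a_-X_0U_L+z_L,\qquad\|z_L\|_1\to0 .
\]
Therefore
\[
 \beta_L(a)_-=a_-X_0(U_L)_-+(z_L)_-,\qquad\beta_L(a)-a=a_-(X_0U_L-1)+z_L .
\]
Both $p(X_0(U_L)_-)$ and $p(X_0U_L)$ are at most $2M$. Hence $\|X_0(U_L)_-\|_1\leq\kappa$ by Lemma \ref{lem:odd}, and $\|X_0U_L-1\|_1\leq2+2\lambda M\leq3$.
\end{proof}

\section{Conjugacy}

\begin{theo}\label{th:conj}
There is an isomorphism $\varphi$ of $A$ onto $B$ such that $\varphi\circ\sigma=\sigma\circ\varphi$. It can be chosen so that
\begin{enumerate}
\item[(i)] $\varphi(A_{\loc})$ is a $\|\cdot\|_1$-dense subalgebra of $B^1$;
\item[(ii)] $\dist(\varphi^{-1}(e),A_R)=O(R^{-1/2})$ as $R\to\infty$.
\end{enumerate}
\end{theo}

\begin{proof}
Let $b_1,b_2,\ldots$ be a list of the even Pauli monomials in which each occurs infinitely often. Starting from $L_0=1$, $\varphi_0=\id$ and $F_0=\{X_0,Z_0\}$, we choose inductively integers $L_k$, automorphisms $\varphi_k$ of $A$ and finite sets $F_k\subset\D$ such that
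\begin{enumerate}
\item[(a)] $L_k\geq4L_{k-1}$ and $\varphi_k=\beta_{L_k}\circ\varphi_{k-1}$,
\item[(b)] $\|\varphi_k(a)_-\|_1\leq\kappa\|\varphi_{k-1}(a)_-\|_1+2^{-k}$ for $a\in F_{k-1}$,
\item[(c)] $\|\varphi_k(a)-\varphi_{k-1}(a)\|_1\leq3\|\varphi_{k-1}(a)_-\|_1+2^{-k}$ for $a\in F_{k-1}$,
\item[(d)] $F_k=F_{k-1}\cup\{\varphi_k^{-1}(b_k)\}$.
\end{enumerate}
This is possible. Each $\beta_L$ maps $\D$ onto itself, so $\varphi_{k-1}(F_{k-1})$ is a finite subset of $\D$. By Proposition \ref{prop:key}, (b) and (c) hold for all large $L_k$. The set defined by (d) again lies in $\D$.

Let $a\in F_k$. Summing (b) gives
\begin{equation}\label{eq:sum1}
 \sum_{m\geq k}\|\varphi_m(a)_-\|_1\leq\frac{\|\varphi_k(a)_-\|_1+2^{-k}}{1-\kappa},
\end{equation}
and then (c) gives
\begin{equation}\label{eq:sum2}
 \sum_{m>k}\|\varphi_m(a)-\varphi_{m-1}(a)\|_1\leq\frac{4\,(\|\varphi_k(a)_-\|_1+2^{-k})}{1-\kappa}.
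\end{equation}
By \eqref{eq:sum1} and \eqref{eq:sum2} with $k=0$, the sequences $\varphi_m(X_0)$ and $\varphi_m(Z_0)$ converge in $A^1$ to even elements. Since the $\varphi_m$ are homomorphisms commuting with $\sigma$, the same holds for $\varphi_m(a)$ with any $a\in A_{\loc}$.

It follows that $\varphi(a)=\lim_m\varphi_m(a)$ exists in the operator norm for every $a\in A$. The limit $\varphi$ is a unital isometric $*$-homomorphism of $A$ into $B$. It commutes with $\sigma$ and maps $A_{\loc}$ into $B^1$.

Now let $a_k=\varphi_k^{-1}(b_k)\in F_k$. Since $\varphi_k(a_k)=b_k$ is even, \eqref{eq:sum2} gives
\[
 \|\varphi(a_k)-b_k\|_1\leq\frac{2^{2-k}}{1-\kappa}.
\]
By Lemma \ref{lem:tail} with $\pi=\varphi$, each $\varphi(a_k)$ lies in the $\|\cdot\|_1$-closure of $\varphi(A_{\loc})$. Hence this closure contains every even Pauli monomial, which proves (i). As $\varphi(A)$ is norm closed, we also get $\varphi(A)=B$.

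It remains to prove (ii). Let $h=\varphi^{-1}(e)$. Since $\|\varphi_k^{-1}(e)-h\|=\|e-\varphi_k(h)\|\to0$, we have $h=e+\sum_{k\geq1}h_k$, where
\[
 h_k=\varphi_k^{-1}(e)-\varphi_{k-1}^{-1}(e)
 =-\int_0^{1/6}\beta_{L_1}^{-1}\circ\cdots\circ\beta_{L_{k-1}}^{-1}\circ\gamma^{L_k}_{-t}(y_k)\,dt
\]
and $y_k=D_{L_k}(e)$. By \eqref{eq:rel}, $y_k\in A_{2L_k}$ and $\|y_k\|\leq4L_k^{-1/2}$. In particular $\|h_k\|\leq L_k^{-1/2}$.

Suppose that $R\geq4L_k$, and put $s_j=2^{j-k}R/4$ for $1\leq j\leq k$. Apply the $k$ automorphisms in the integrand one at a time, in the order $j=k,\ldots,1$. After the one with index $j$, apply the expectation $E_r$ with $r=2L_k+s_k+\cdots+s_j$. The norm never increases, and the final element lies in $A_R$ because $\sum_js_j\leq R/2$. By Lemma \ref{lem:est}(iii) and $L_j\leq4^{j-k}L_k$, this element differs from the integrand by at most
\[
 48\,\|y_k\|\sum_{j=1}^k\frac{L_j}{s_j}\leq384\,\|y_k\|\,\frac{L_k}{R}.
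\]
Thus $\dist(h_k,A_R)\leq256\,L_k^{1/2}/R$. For $R\geq1$ we conclude that
\[
 \dist(h,A_R)\leq\frac{256}{R}\sum_{4L_k\leq R}L_k^{1/2}+\sum_{4L_k>R}L_k^{-1/2}=O(R^{-1/2}),
\]
since by (a) both sums are dominated by geometric series.
\end{proof}

\section{Flows}

We recall the description of $B$ by fermions (see \cite{A} and \cite[Section 5.2]{BR}). Let $c^*(f)$, $f\in\ell^2(\Z)$, be the creation operators of the CAR algebra, linear in $f$, and let $c(f)=c^*(f)^*$. Then $\|c(f)\|=\|f\|$. Write $c_j=c(\xi_j)$, where $(\xi_j)$ is the standard basis, and let $S\xi_j=\xi_{j+1}$.

The Jordan--Wigner transformation identifies $B$ with the even part of the CAR algebra in such a way that
\[
 Z_j=1-2c_j^*c_j,\qquad X_jX_{j+1}=(c_j^*-c_j)(c_{j+1}^*+c_{j+1}).
\]
Then $B_{\loc}$ consists of the even polynomials in the $c_j$ and $c_j^*$, and $e=c_0^*c_1+c_1^*c_0$. The automorphism $\sigma|B$ is the restriction of the one given by $c^*(f)\mapsto c^*(Sf)$.

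A bounded self-adjoint operator $T$ on $\ell^2(\Z)$ defines a flow $\rho^T$ on $B$, by restricting $c^*(f)\mapsto c^*(\exp(itT)f)$. If $T=\sum_l|f_l\rangle\langle g_l|$ has finite rank, then
\[
 \rho^T_t=\Ad\exp(it\,d\Gamma(T)),\qquad d\Gamma(T)=\sum_lc^*(f_l)c(g_l)\in B .
\]
If $T_N\to T$ strongly and $\sup_N\|T_N\|<\infty$, then $\exp(itT_N)\to\exp(itT)$ strongly. Hence $\rho^{T_N}_t(b)\to\rho^T_t(b)$ for each $b\in B$, uniformly for $t$ in compact sets.

We fix an isomorphism $\varphi$ as in Theorem \ref{th:conj}.

\begin{theo}\label{th:shift}
There is a flow $\alpha$ on $A$ with $\alpha_1=\sigma$. Moreover there is a self-adjoint $q\in A$ such that
\[
 \alpha_t(a)=\lim_{N\to\infty}\Ad\exp\Big(it\sum_{|j|\leq N}\sigma^j(q)\Big)(a),\qquad a\in A,
\]
uniformly for $t$ in compact sets.
\end{theo}

\begin{proof}
Let $P=-i\log S$, with the principal branch of the logarithm. Then $P$ is bounded and self-adjoint, commutes with $S$, and satisfies $\exp(iP)=S$. Put $\alpha_t=\varphi^{-1}\circ\rho^P_t\circ\varphi$. Since $\rho^P_1=\sigma|B$, we have $\alpha_1=\sigma$.

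Let
\[
 q=\tfrac12\,\varphi^{-1}\big(c^*(P\xi_0)c(\xi_0)+c^*(\xi_0)c(P\xi_0)\big),
\]
and let $\chi_N$ be the projection onto the span of the $\xi_j$ with $|j|\leq N$. Then $\varphi$ maps $\sum_{|j|\leq N}\sigma^j(q)$ to $d\Gamma(P_N)$, where $P_N=\frac12(P\chi_N+\chi_NP)$. The $P_N$ are uniformly bounded and converge strongly to $P$, which gives the second assertion.
\end{proof}

\begin{theo}\label{th:aa}
There are a self-adjoint $h\in A$ with $\dist(h,A_R)=O(R^{-1/2})$ and a flow $\tau$ on $A$ commuting with $\sigma$ which have the following properties.
\begin{enumerate}
\item[(i)] For every $a\in A_{\loc}$ the series
\[
 \delta(a)=i\sum_{j\in\Z}[\sigma^j(h),a]
\]
converges unconditionally in norm. The closure of $\delta$ is the generator of $\tau$.
\item[(ii)] $\tau_t(a)=\lim_N\Ad\exp\big(it\sum_{|j|\leq N}\sigma^j(h)\big)(a)$ for $a\in A$, uniformly for $t$ in compact sets.
\item[(iii)] There is a dense $*$-subalgebra $\mathcal C$ of $A$, invariant under $\sigma$ and $\tau$, such that $\|[\tau_t(a),b]\|=O(|t|^{-n})$ for all $a,b\in\mathcal C$ and all $n$. In particular
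\[
 \lim_{|t|\to\infty}\|[\tau_t(a),b]\|=0\qquad\text{for all }a,b\in A.
\]
\end{enumerate}
\end{theo}

\begin{proof}
Let $T=S+S^*$, and put
\[
 h=\varphi^{-1}(e),\qquad\tau_t=\varphi^{-1}\circ\rho^T_t\circ\varphi .
\]
Then $\tau$ commutes with $\sigma$, and the estimate for $h$ is Theorem \ref{th:conj}(ii). We have
\[
 \varphi\Big(\sum_{j\in I}\sigma^j(h)\Big)=H_I=d\Gamma(T_I),\qquad
 T_I=\sum_{j\in I}\big(|\xi_j\rangle\langle\xi_{j+1}|+|\xi_{j+1}\rangle\langle\xi_j|\big).
\]
Here $\|T_I\|\leq2$ and $T_I\to T$ strongly as $I$ increases to $\Z$. This proves (ii).

Let $\delta_0$ be the generator of $\rho^T$. For $b\in B_{\loc}$ we have $\delta_0(b)=i[H_I,b]$ for all large $I$, so $\|\delta_0(b)\|\leq p(b)$. The maps $b\mapsto[H_I,b]$ from $B^1$ to $B$ are uniformly bounded, and $\delta_0$ is closed. It follows that $B^1$ lies in the domain of $\delta_0$, and that
\[
 \delta_0(b)=\lim_Ii[H_I,b],\qquad\|\delta_0(b)\|\leq p(b),\qquad b\in B^1,
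\]
where the limit is along the net of all finite subsets of $\Z$.

The dense subspace $B_{\loc}$ is invariant under $\delta_0$. It consists of analytic elements, because $T$ is bounded. Hence it is a core for $\delta_0$ \cite[3.1.20]{BR}. By Theorem \ref{th:conj}(i) and the last inequality, $\varphi(A_{\loc})$ is also a core. Applying $\varphi^{-1}$ we obtain (i).

Let $\mathcal K$ be the dense subspace of those $f\in\ell^2(\Z)$ whose Fourier transform $\hat f(k)=\sum_jf(j)\exp(ijk)$ is smooth on the circle and vanishes near $k=0$ and $k=\pi$. It is invariant under $S^{\pm1}$ and $\exp(itT)$. For $f,g\in\mathcal K$ and every $n$,
\[
 \langle g,\exp(itT)f\rangle=\frac1{2\pi}\int_{-\pi}^{\pi}\overline{\hat g(k)}\,\hat f(k)\exp(2it\cos k)\,dk=O(|t|^{-n}).
\]
This follows by repeated integration by parts, since the phase has no critical point on the support of the integrand.

Let $\mathcal C_0$ be the span of the even monomials in $c(f)$ and $c^*(f)$, $f\in\mathcal K$. It is a dense $*$-subalgebra of $B$, invariant under $\sigma$ and $\rho^T$. Let $x,y$ be two such monomials. Moving the factors of $\rho^T_t(x)$ past those of $y$ expresses $[\rho^T_t(x),y]$ as a finite sum. Each term is a product of operators bounded uniformly in $t$, multiplied by one of the above inner products or its complex conjugate. Thus (iii) holds with $\mathcal C=\varphi^{-1}(\mathcal C_0)$.
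\end{proof}

\begin{cor}
Let $n,\nu\geq1$ and let $\tilde A=\bigotimes_{\Z^\nu}M_{2^n}$. Each lattice translation of $\tilde A$ is the time-one map of a flow commuting with all lattice translations. Theorem \ref{th:aa} also holds for $\tilde A$, with $\Z^\nu$ in place of $\Z$ and cubes in place of intervals.
\end{cor}

\begin{proof}
Any element of $\Z^\nu$ has the form $mv$, where $m\in\Z$ and $v$ belongs to a basis of $\Z^\nu$. Regard $\tilde A$ as a tensor product of copies of $A$, with $n$ copies for each lattice line parallel to $v$. The tensor product of the flows $t\mapsto\alpha_{mt}$ from Theorem \ref{th:shift} proves the first assertion.

For the second, let $v$ be the first coordinate vector. Take the tensor product of the flows $\tau$, and as energy density the sum of the $n$ copies of $h$ on the line through the origin. Parts (ii) and (iii), and the formula in (i), are checked on elementary tensors. The algebraic tensor product of the domains of the generators is dense and invariant under the product flow, so it is a core. By Theorem \ref{th:aa}(i) it lies in the closure of the local algebra for the graph norm.
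\end{proof}

\begin{rem}
The index of \cite{GNVW} is a homomorphism from the group of automorphisms of finite propagation to the multiplicative group of positive rationals. Its value at $\sigma$ is $2^{\pm1}$, depending on the orientation. Since $\sigma=(\alpha_{1/2})^2$, the index has no extension to a rational valued homomorphism on the centralizer of $\sigma$ in $\operatorname{Aut}(A)$. This does not conflict with \cite{RWW}, where the automorphisms are required to be approximately local uniformly over all intervals.
\end{rem}

\begin{rem}\label{rem:N}
It is asserted in \cite{N} that a flow on a spin lattice cannot be asymptotically abelian in norm if it commutes with the shift, is approximately inner, and has a generator given on each local algebra by the commutator with a local or quasi-local element. The flow $\tau$ has all these properties, because any derivation of $A_R$ into $A$ is implemented by an element of $A$. So the assertion fails in this generality.

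Our results do not cover interactions of finite range, nor chains whose local dimension is not a power of $2$. For $\nu\geq2$ we do not know whether the whole action of $\Z^\nu$ on $\tilde A$ extends to an action of $\R^\nu$.
\end{rem}

\end{document}
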